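\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hp}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathcal P}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\TT}{\mathcal T}
\newcommand{\KK}{\mathcal K_{CA}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title{Universality of the Cusp-Airy Process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
At a cuspidal turning point, the arctic curve of a random lozenge tiling has a cusp tangent to a lattice direction. Duse, Johansson and Metcalfe showed that the Cusp-Airy process appears at such a point in interlacing particle systems with a sufficiently regular top line. We prove that it appears at every cuspidal turning point of every simply connected polygon. On the way we show, with no genericity assumption, that the height function of such a polygon of size $n$ stays within $n^\epsilon$ of its limit shape. We also replace the regularity assumptions on the top line by one local condition.
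\end{abstract}

\tableofcontents

\section{Introduction and Results}

\subsection{The Cusp-Airy Kernel}

A uniformly random lozenge tiling of a large polygon has liquid and frozen regions, separated by the arctic curve. This paper concerns the cusps of that curve whose tangent is a lattice direction, called \emph{cuspidal turning points} by Okounkov and Reshetikhin \cite{OR}. Inside such a cusp two frozen phases meet along the tangent. We study the lozenges of the third type near the tip. Their scaling is discrete across the tangent and of order $n^{1/3}$ along it. The limit kernel was obtained by Duse, Johansson and Metcalfe \cite{DJM}.

\begin{Def}
For $r,s\in\Z$ and $\xi,\tau\in\R$, put $\psi_{\xi,r}(w)=w^re^{w^3/3-\xi w}$ and
\begin{multline}\label{CA}
\KK((\xi,r),(\tau,s))=-1_{\tau\ge\xi}1_{s>r}\frac{(\tau-\xi)^{s-r-1}}{(s-r-1)!}\\
+\frac1{(2\pi i)^2}\int_{\mathscr L_L+\mathscr C_{out}}dz\int_{\mathscr L_R+\mathscr C_{in}}dw\,\frac{\psi_{\xi,r}(w)}{\psi_{\tau,s}(z)(w-z)}.
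\end{multline}
Here $\mathscr L_R$ runs from $\infty e^{-\pi i/3}$ to $\infty e^{\pi i/3}$, and $\mathscr L_L$ from $\infty e^{-2\pi i/3}$ to $\infty e^{2\pi i/3}$. Between them lies the counterclockwise circle $\mathscr C_{out}$ around $0$, and inside it the clockwise circle $\mathscr C_{in}$ around $0$. The \emph{Cusp-Airy process} is the determinantal process on $\R\times\Z$ with this kernel.
\end{Def}

The main theorem of \cite{DJM} gives this limit for interlacing patterns with a fixed top line. The top line must jump from empty to full without a single defect, and its Cauchy transform must converge at the rate $o(n^{-2/3})$. For polygons with a random top line, such as the hexagon with a corner removed, the result of \cite{DJM} is conditional.

The universal edge fluctuation conjecture (see \cite[Section 9]{ADPZ} and \cite{HYZ}) predicts that the local limit at a point of the arctic curve depends only on the type of the point. It was proved at tangency points with sides by Aggarwal and Gorin \cite{AG}, at smooth points by Aggarwal and Huang \cite{AH}, and at ordinary cusps by Huang, Yang and Zhang \cite{HYZ}. The last two papers make genericity assumptions which forbid a cuspidal turning point anywhere in the polygon, and \cite{HYZ} lists universality at such points as an open problem.

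More recently, Adler and van Moerbeke \cite{AvM} found a related transversal kernel in a solvable model. Huang \cite{Hu} proved Gaussian free field fluctuations for polygons with cyclically oriented sides and connected liquid region, by approximating the inverse Kasteleyn matrix. His survey of local statistics cites a universality result for a distinct ``Airy-cusp'' geometry, and for cuspidal turning points only \cite{DJM}. We do not use his approximation.

We prove the conjecture at cuspidal turning points for all simply connected polygons. Polygons with holes are not treated.

\subsection{Random Lozenge Tiling Model}

The triangular lattice has vertices $(x,t)\in\Z^2$ and edges in the \emph{lattice directions} $(1,0)$, $(0,1)$, $(1,1)$. A \emph{height function} is an integer function whose increment along each of these vectors is $0$ or $1$. Delete the edges $(1,0)$ and $(0,1)$ with increment $1$, and the edges $(1,1)$ with increment $0$. This leaves a tiling by yellow, blue and red lozenges, respectively. Thus there is a \emph{red lozenge at $(x,t)$} when $h(x+1,t+1)=h(x,t)$.

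We extend height functions linearly to the faces and write $h_n(p)=h(np)/n$. Gradients $(\rho_1,\rho_2)$ lie in the triangle $\TT$ with vertices $(0,0)$, $(1,0)$, $(0,1)$, and we put $\rho_3=1-\rho_1-\rho_2$. The \emph{symmetries} of the model are generated by the point reflection $(x,t,h)\mapsto(-x,-t,-h)$ and the permutations of the coordinates of
\[
\Gamma(x,t,h)=(h-x,\,h-t,\,h).
\]
These permutations permute the $\rho_i$.

Let $\PP$ be the interior of a tileable simple polygon with vertices in $\Z^2$ and sides in lattice directions. Let $h$ be the height function of a uniformly random tiling of $n\PP$. It is constant along horizontal and vertical sides and has slope one along diagonal sides. We normalise it so that the boundary values of $h_n$ do not depend on $n$.

A random height function is \emph{Gibbs} on a finite set $V$ of vertices if, given its values off $V$, it is uniform among all extensions. We use the standard \emph{monotone coupling} \cite{CEP,CKP}. If $h$ and $g$ are Gibbs on $V$, and their given values satisfy $h\le g+c$ on the outer neighbours of $V$, then their conditional laws can be coupled so that $h\le g+c$ on $V$.

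An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(n^{-k})$ for every $k$, uniformly in the parameters. Constants $c,C$ do not depend on $n$, and $\Hp$ is the upper half plane.

\subsection{Asymptotic Geometry}

The function $h_n$ converges to the \emph{limit shape} $H$. This is the unique maximiser of $\int_\PP\sigma(\nabla H)$ among functions with the given boundary values and gradient in $\TT$ \cite{CKP,DS}. The entropy $\sigma$ is continuous, concave, positive inside $\TT$ and zero on $\partial\TT$. The \emph{liquid region} $\LL$ is the open set where $H$ is $C^1$ with gradient inside $\TT$, and $\EE=\partial\LL$ is the \emph{arctic curve}. On $\LL$ the \emph{complex slope} $U\in\Hp$ is defined by
\begin{equation}\label{slope}
\arg(1+U)=\pi\rho_2,\qquad \arg U=\pi(1-\rho_3).
\end{equation}
We need the following description, due to Kenyon and Okounkov \cite{KO} and to Astala, Duse, Prause and Zhong \cite{ADPZ}. It is collected in \cite[Sections 2 and 3]{AH}, whose slope $f$ is related to ours by $U=-f/(1+f)$.

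\begin{Prop}\label{geom}
\begin{itemize}
\item[(a)] In $\LL$, the function $U$ is real analytic and $\partial_tU=U\partial_xU$.
\item[(b)] The curve $\EE$ is algebraic, and its only singularities are ordinary cusps and tacnodes. Let $(x_0,t_0)\in\EE$ have a non-horizontal tangent. On each of the one or two local components of $\LL$ at this point, $U$ tends to a real number $u_0$, and
\[
x+tU=Q(U)
\]
for a function $Q$ that is real analytic near $u_0$. The root $u_0$ of $Q(u)=x_0+t_0u$ is triple at a cusp and double otherwise.
\item[(c)] Finitely many segments in lattice directions cut $\PP\setminus\overline\LL$ into pieces, on each of which $\nabla H$ is a fixed vertex of $\TT$.
\end{itemize}
\end{Prop}

The tangent in (b) is the line $x+tu_0=Q(u_0)$. Let $(x_c,t_c)$ be a cuspidal turning point. After a symmetry we have $u_0=-1$ and
\[
Q(u)-x_c-t_cu=-b(1+u)^3+O((1+u)^4),\qquad b>0.
\]
In the coordinates
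\begin{equation}\label{zy}
z=x-t-(x_c-t_c),\qquad y=t_c-t,
\end{equation}
the arctic curve near the cusp is then $27bz^2=4y^3(1+o(1))$.

\subsection{Main Theorem}

\begin{Thm}\label{main}
Let $(x_c,t_c)$ be a cuspidal turning point of $\PP$, normalised as above. Then $x_c-t_c$ is an integer. Give a red lozenge at $(x,t)$ in the tiling of $n\PP$ the coordinates
\[
\xi=\frac{nx_c-x}{(bn)^{1/3}},\qquad r=x-t-n(x_c-t_c).
\]
As $n\to\infty$, the red lozenges converge in distribution to the Cusp-Airy process. That is, for continuous $\phi:\R\times\Z\to[0,1]$ with compact support,
\[
\lim_{n\to\infty}\E\Big[\prod_j(1-\phi(\xi_j,r_j))\Big]=\det(I-\phi\KK)_{L^2(\R\times\Z)}.
\]
\end{Thm}

The global input is the following estimate. Aggarwal and Huang \cite{AH} proved it for polygons without tacnodes, cuspidal turning points and two further degenerate configurations.

\begin{Thm}\label{rigid}
For every $\PP$ and every $\epsilon>0$, w.o.p.\ $\max_{\overline\PP}|h_n-H|\le n^{\epsilon-1}$.
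\end{Thm}

\subsection{Interlacing Model}

Let $\beta\subset\Z$ have $N$ elements. An \emph{interlacing pattern} with \emph{top line} $\beta$ has $N-t$ particles on line $t$, with $\beta$ on line $0$. Consecutive lines $(x_i)$ and $(x'_i)$ satisfy $x_i\ge x'_i>x_{i+1}$. Its height function at $(x,t)$ is minus the number of particles on line $t$ at positions $\ge x$, plus an integer constant. Patterns are always chosen uniformly given the top line, so they are Gibbs on the lines $t\ge1$.

\begin{Thm}\label{fixed}
Consider a sequence of top lines, integers $T$ and numbers $M$ with $M\to\infty$, $M/T\to0$, $\limsup T/N<1$ and $\min\beta\to-\infty$. Suppose that
\begin{equation}\label{crit}
\sum_{k\in\beta}\frac M{M\zeta-k}-\sum_{k=0}^T\frac M{M\zeta-k}\longrightarrow\zeta^2\qquad\text{for every }\zeta\in\Hp.
\end{equation}
Use the coordinates $\xi=(T-x)M/T$ and $r=x-t$, and let $K$ be the correlation kernel of the red lozenges. Then, after a conjugation, $(T/M)K-\KK\to0$ uniformly on compact sets. In particular the red lozenges converge to the Cusp-Airy process.
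\end{Thm}

\begin{rem}
Place the jump of the top line at $0$. By Taylor expansion, Assumptions 1--4 of \cite{DJM} imply \eqref{crit} with $T\asymp N$ and $M\asymp N^{2/3}$. Condition \eqref{crit} needs no limit measure and allows $T=o(N)$, which we will use. It also allows defects. Moving a particle by one step changes the left side by $O(1/M)$, so any rearrangement of total displacement $o(M)$ leaves the limit unchanged.
\end{rem}

\subsection{Outline of the Paper}

Section \ref{s:kernel} proves Theorem \ref{fixed}, using descent contours that do not depend on the top line. Section \ref{s:local} approximates $H$ near any point of $\overline\LL$ by an interlacing pattern. The estimate there follows the method of characteristics of Huang and Landon \cite{HL}; see \cite{GH} for related discrete dynamics. Section \ref{s:rigid} proves Theorem \ref{rigid}, and Section \ref{s:main} proves Theorem \ref{main}.

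Comparing a tiling with local solvable models through monotone couplings is the strategy of \cite{LT,Agg,AH,HYZ}. The main new step is the barrier in Section \ref{s:rigid}. It is built only from translates of $H$, by the doubling of variables familiar from viscosity solutions \cite{CL}. We therefore never perturb the limit shape, and its singularities cause little extra work.

\section{The Kernel for a Fixed Top Line}\label{s:kernel}

\subsection{Integrand}

Put
\[
\Psi_{x,t}(w)=\frac{\prod_{k\in\beta}(w-k)}{\prod_{k=x-t}^x(w-k)},\qquad\Psi_j=\Psi_{x_j,t_j}.
\]
By \cite[Proposition 1.1]{DJM}, which builds on \cite{Pet,DM}, the red lozenges with $1\le t<N$ and $x-t\ge\min\beta$ are determinantal with kernel
\begin{equation}\label{kernel}
K((x_1,t_1),(x_2,t_2))=\frac{\pm1}{(2\pi i)^2}\oint dz\oint dw\,\frac{\Psi_1(w)}{\Psi_2(z)(z-x_2)(w-z)}.
\end{equation}
If $x_1\ge x_2$, the sign is $+$ and the $z$-contour surrounds the points of $\beta$ that are $<x_2$. Otherwise the sign is $-$ and it surrounds those that are $\ge x_2$. The $w$-contour surrounds the $z$-contour and $[x_1-t_1,x_1]$. Both are counterclockwise.

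By compactness it is enough to consider sequences of points $(x,t)$ with $r$ fixed and $\xi$ convergent. Put $\varepsilon=M/x$ and
\[
G(\zeta)=\zeta(1-\varepsilon\zeta)\,\partial_\zeta\log\Psi_{x,t}(M\zeta),\qquad c_{x,t}=\Psi_{x,t}(iM)/\psi_{\xi,r}(i).
\]

\begin{Lem}\label{pick}
We have $\Psi_{x,t}(M\zeta)/c_{x,t}\to\psi_{\xi,r}(\zeta)$ locally uniformly in $\C\setminus\{0\}$. Moreover, there is an $R$ such that eventually
\begin{equation}\label{imG}
\im\frac{G(\zeta)}{\zeta^2}\ge\frac{\im\zeta}{|\zeta|^2}\qquad(\zeta\in\Hp,\ |\zeta|\ge R).
\end{equation}
\end{Lem}

\begin{proof}
Let $\nu_k=1_{k\in\beta}-1_{r\le k\le x}$, $a_k=k/M$ and $m_k=-\nu_ka_k(1-k/x)$. Then $G(\zeta)$ is a real affine function plus $\sum_km_k/(a_k-\zeta)$. All $m_k$ are nonnegative, except possibly those with $|k|\le|r|$, which are $O(1/M)$.

The hypothesis \eqref{crit} concerns $\Psi_{T,T}$. Including the factors by which $\Psi_{x,t}$ differs from it gives $G(\zeta)\to\zeta^3-\xi\zeta+r$ on $\Hp$. Comparing $\im G(i\eta)/\eta$ at two values $\eta\ne\eta'$, we get
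\[
\sum_k\frac{m_k}{(a_k^2+\eta^2)(a_k^2+\eta'^2)}\to1.
\]
Subtract the cases $(\eta,\eta')=(1,2)$ and $(1,3)$. It follows that $\sum_{|a_k|\le R}|m_k|\to0$ for every $R$, and then that $\sum_{|a_k|>1}m_k/a_k^4\to1$. In particular, eventually $\nu_k=0$ whenever $1/R\le|a_k|\le R$. Write
\[
G(\zeta)=A+B\zeta+\sum_{|a_k|\le1}\frac{m_k}{a_k-\zeta}+\zeta^2F(\zeta),\qquad F(\zeta)=\sum_{|a_k|>1}\frac{m_k/a_k^2}{a_k-\zeta},
\]
with $A,B$ real. Then $F(\zeta)-F(0)\to\zeta$ locally uniformly. Hence $A\to r$, $B\to-\xi$, $F(0)\to0$, and $G$ converges locally uniformly in $\C\setminus\{0\}$. Integration gives the first claim.

For $|\zeta|\ge2$ we have $|\im(G/\zeta^2-F)|\le C\im\zeta/|\zeta|^2$. For $|\zeta|\ge R$ and real $a$ we have $|a-\zeta|^2\le2(a^2+R^2)|\zeta|^2/R^2$. So eventually
\[
\frac{\im F(\zeta)}{\im\zeta}\ge\frac{R^2}{2|\zeta|^2}\,\frac{\im F(iR)}R\ge\frac{R^2}{3|\zeta|^2}.
\]
Taking $R$ large proves \eqref{imG}.
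\end{proof}

\subsection{Global Choice of Contours}

Consider the Szeg\H o curve $|(1-\varepsilon\zeta)e^{\varepsilon\zeta}|=1$. It consists of a loop around $1/\varepsilon$, which leaves $0$ at the angles $\pm\pi/4$, and two unbounded branches. These leave $0$ at the angles $\pm3\pi/4$ and stay in $\pi/2\le|\arg\zeta|\le3\pi/4$. Along the curve, $\zeta\,d\zeta/(1-\varepsilon\zeta)$ is purely imaginary. Moving away from $0$ in $\Hp$, we therefore have
\[
d\log|\Psi_{x,t}(M\zeta)|=\mp\im\frac{G(\zeta)}{\zeta^2}\;\frac{|\zeta|\,|d\zeta|}{|1-\varepsilon\zeta|},
\]
with $-$ on the loop and $+$ on the branch. By \eqref{imG}, for $|\zeta|\ge R$ the change is monotone, at a rate at least $\sin(\arg\zeta)/(1+\varepsilon|\zeta|)$. Hence, for $|\zeta|\ge1$,
\begin{equation}\label{tails}
\Big|\frac{\Psi_{x,t}(M\zeta)}{c_{x,t}}\Big|\le Ce^{-c|\zeta|}\ \text{ on the loop},\qquad
\Big|\frac{\Psi_{x,t}(M\zeta)}{c_{x,t}}\Big|\ge c|\zeta|^2\ \text{ on the branches}.
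\end{equation}

Let $\mathscr W$ be the part $|\zeta|\ge1$ of the loop for $x_1$, closed by the arc of $|\zeta|=1$ through $-1$, and oriented counterclockwise. Let $\mathscr Z$ be the part $|\zeta|\ge2$ of the branches for $x_2$, joined by the arc of $|\zeta|=2$ through $2$, and oriented upwards. The two contours cross transversally at points $z_0\in\Hp$ and $\bar z_0$.

\subsection{Local Analysis}

\begin{proof}[Proof of Theorem \ref{fixed}]
Rescale both variables in \eqref{kernel} by $M$. The $z$-integrand has no poles in $[x_2-t_2,x_2-1]/M$. So the $z$-contour, with its sign, can be replaced by $\mathscr Z$ closed by a large arc. The arc is on the left if $x_1\ge x_2$ and on the right otherwise. Now shrink the $w$-contour to $\mathscr W$. This picks up the residue at $w=z$ for the points $z$ outside $\mathscr W$. In the remaining double integral the large arc contributes nothing in the limit. Thus
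\begin{multline*}
K=\frac M{(2\pi i)^2}\int_{\mathscr Z}dz\oint_{\mathscr W}dw\,\frac{\Psi_1(Mw)}{\Psi_2(Mz)(Mz-x_2)(w-z)}\\
+\frac M{2\pi i}\int_{z_0}^{\bar z_0}\frac{\Psi_1(Mz)\,dz}{\Psi_2(Mz)(Mz-x_2)}.
\end{multline*}
The last integrand has poles only near $0$ and, if $x_1\ge x_2$, in $[x_2,x_1]/M$. So its path can be taken on $|z|=2$, to the left of $0$ if $x_1\ge x_2$ and to the right otherwise.

Multiply by $(T/M)c_{x_2,t_2}/c_{x_1,t_1}$. On $\mathscr Z$, the factor $T/(Mz-x_2)$ is bounded and tends to $-1$. By Lemma \ref{pick} and \eqref{tails}, the result is
\[
\frac1{(2\pi i)^2}\int dz\int dw\,\frac{\psi_{\xi,r}(w)}{\psi_{\tau,s}(z)(w-z)}+\frac1{2\pi i}\int_{\bar z_0}^{z_0}z^{r-s}e^{(\tau-\xi)z}\,dz+o(1).
\]
Here both limiting contours run upwards, and the last path passes to the left of $0$ exactly when $\tau\ge\xi$.

Move the $w$-contour to the right, to $\mathscr L_R+\mathscr C_{in}$. The residue at $w=z$ subtracts the single integral taken to the right of $0$, and what is left of the single integrals is the first term of \eqref{CA}. The $z$-contour is now equivalent to $\mathscr L_L+\mathscr C_{out}$. This proves the convergence of the kernel. Convergence of the process follows from Hadamard's inequality.
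\end{proof}

\section{Local Models}\label{s:local}

\subsection{Local Solutions}

\begin{Def}
A \emph{local solution} at the origin is a bounded smooth function $U(w,t)\in\Hp$, defined for $w\in\Hp$ and real $t$ with $|w|,|t|<r_0$, with the following properties. It is holomorphic in $w$, extends continuously to real $w$, and satisfies $\partial_tU=U\partial_wU$. Moreover, $\im U(x,0)\ge c|x|^{1/2}$ for all small $x$ of at least one sign.
\end{Def}

Put $m=\log(1+1/U)$, so that $-\pi<\im m<0$ and
\begin{equation}\label{sin}
\sin|\im m|=\frac{\im U}{|U||1+U|}.
\end{equation}
By Harnack's inequality, $\im U\ge c\im w$ for $|w|,|t|\le r_0/2$. The form $m\,dw-\log(1+U)\,dt$ is closed, and we let $\Lambda$ be a primitive. The \emph{height} of the local solution is $\hat H(x,t)=-\im\Lambda(x+i0,t)/\pi$. Its gradient is given by \eqref{slope} wherever $U\ne0,-1$. If $U(w,t)=u$, then $U=u$ along the \emph{characteristic} $(w-su,t+s)$, and along it
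\begin{equation}\label{char}
\frac{d\Lambda}{ds}=-u\log(1+1/u)-\log(1+u).
\end{equation}

\begin{Lem}\label{chart}
Let $q_0\in\overline\LL$, and fix a local component of $\LL$ at $q_0$. After a symmetry there is a local solution at $q_0$ with the following property. If $q_0$ is liquid or a cusp, then $\hat H=H$ near $q_0$. Otherwise $\hat H=H$ near $q_0$ on the side of the tangent that contains the component.
\end{Lem}

\begin{proof}
Move $q_0$ to the origin. If it is liquid, continue the complex slope analytically in $x$. Otherwise arrange that $u_0$ is finite, so that $Q(u)=c(u-u_0)^j+\cdots$ with $j\in\{2,3\}$. If $j=3$, use the point reflection to make $c<0$.

For small $w\in\Hp$ and small real $t$, the equation $Q(u)-tu=w$ has $j$ roots near $u_0$, none of them real. The number in $\Hp$ is therefore constant, and at $t=0$ it is one. This root $U(w,t)$ is a local solution. The real points where it is not real form one side of the discriminant curve. By Proposition \ref{geom}(b) this side is the given component, and $U$ is the complex slope there. So we can normalise $\hat H=H$ on the component.

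It remains to consider the two thin regions between the component and its tangent. In each of them $U$ is real. It is different from $0$ and $-1$, since it can take these values only on the tangent. Hence $\hat H$ is affine there. So is $H$ near $q_0$, by Proposition \ref{geom}(c). The two agree on a curved arc, so they are equal.
\end{proof}

\subsection{Choice of the Top Line}

\begin{Lem}\label{top}
Fix a local solution at the origin and $k\ge1$. There are $r_1,C>0$ such that the following holds for all $(x_*,t_*)$ close enough to the origin. There is a density $0\le\tilde\rho\le1$, supported in $[-C,C]$ and of mass at least $1/C$, which equals $\partial_x\hat H(\cdot,t_*)$ on $[x_*-r_1,x_*+r_1]$ and satisfies
\[
\Big|\int\frac{\tilde\rho(x)\,dx}{w-x}-m(w,t_*)\Big|\le C|w-x_*|^k\qquad(w\in\Hp,\ |w-x_*|\le r_1/2).
\]
\end{Lem}

\begin{proof}
Start with $\rho=\partial_x\hat H(\cdot,t_*)$ on $[-r_0,r_0]$, and let $f(w)$ be $m(w,t_*)$ minus the Cauchy transform of $\rho$. Then $\im f$ is bounded and has zero boundary values on $(-r_0,r_0)$. By reflection, $f$ is real analytic in $|w|<r_0$, and it is bounded on $|w|\le r_0/2$ uniformly in $t_*$.

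Add to $\rho$ the indicator function of an interval outside $[-r_0,r_0]$, choosing its side and length so that the new $f$ vanishes at $x_*$. Then $|f|\le Cr_1$ on $|w-x_*|\le r_1$, with $C$ independent of the small number $r_1$.

Let $I$ be one of the intervals $x_*\pm[r_1,2r_1]$. By \eqref{sin}, we can choose it so that $\min(\rho,1-\rho)\ge c\sqrt{r_1}$ on $I$ when $(x_*,t_*)$ is close to the origin. The functions $(x-x_*)^{-j}$, $1\le j\le k$, are linearly independent on $I$. By scaling, there is a real function on $I$, bounded by $C_kr_1$, whose Cauchy transform has the same first $k$ Taylor coefficients at $x_*$ as $f$. Add it to $\rho$, with $r_1$ so small that $C_kr_1<c\sqrt{r_1}/2$.
\end{proof}

Let $\tilde H$ be the primitive of $\tilde\rho$ that agrees with $\hat H(\cdot,t_*)$ near $x_*$.

\subsection{Concentration for the Local Models}

\begin{Prop}\label{model}
Fix $0<\epsilon<1/3$, $0<\delta<1/12$ and $k\ge1/\epsilon$. Let $(x_*,t_*)$ be as in Lemma \ref{top}, with $nt_*\in\Z$. Let $g$ be the height function of a pattern with top line at $t=nt_*$, and suppose that $|g(x,nt_*)-n\tilde H(x/n)|\le Cn^\delta$ for all $x$. Then w.o.p.
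\[
|g_n(x,t)-\hat H(x,t)|\le n^{5\delta-1}\qquad\text{for }|x-x_*|\le n^{-\epsilon},\ 0\le t-t_*\le n^{-\epsilon}.
\]
\end{Prop}

Such top lines exist, since $\lfloor n\tilde H(x/n)\rfloor$ defines one. We first look at a single step of a pattern. Write $\nabla p(w)=p(w)-p(w-1)$.

\begin{Lem}\label{step}
Let $p$ be the monic polynomial whose zeros are the $N$ particles of a line, and let $\tilde p$ be that of the next line. Put $U(w)=p(w-1)/\nabla p(w)$ and $Z=N\tilde p/\nabla p$. Given $p$, for $w\in\Hp$,
\[
\E Z(w)=1,\qquad\E|Z(w)-1|^2\le\frac{\im U(w)}{\im w}.
\]
\end{Lem}

\begin{proof}
By Weyl's formula, the law of the next line $x'$ is proportional to the Vandermonde determinant $V(x')$ on $\prod_i(x_{i+1},x_i]$. Write each power $w^a$ as $\nabla$ of a polynomial with leading term $w^{a+1}/(a+1)$, and sum the determinant row by row. This gives
\[
\sum_{x'}V(w_1,\dots,w_l,x')=\frac{\nabla_{w_1}\cdots\nabla_{w_l}V(w_1,\dots,w_l,x)}{(N+l-1)!}.
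\]
The cases $l=0,1$ give $\E Z=1$. Since $\nabla(wp)=(w+U)\nabla p$, the case $l=2$ gives
\[
\E\,Z(w_1)Z(w_2)=\frac N{N+1}\Big(1+\frac{U(w_1)-U(w_2)}{w_1-w_2}\Big).
\]
Take $w_1=w$ and $w_2=\bar w$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
We work in lattice units, number the lines from the top line, and put $K=n^\delta$. Let $p_j,U_j,Z_j$ refer to line $j$, and set
\[
\Lambda_j(w)=\int_0^1\log p_j(w-a)\,da+\text{const},\qquad m_j=\Lambda_j'=\log(1+1/U_j).
\]
The constant is chosen so that $\im\Lambda_j$ is the Poisson integral of $-\pi g$ on line $j$. The function $m_j$ is the Cauchy transform of a density with values in $\{0,1\}$. So $-\pi<\im m_j<0$ and $U_j\in\Hp$. Let $\Lambda^*_j(w)=n\Lambda(w/n,t_*+j/n)$. By Lemma \ref{top} and the assumption on the top line,
\begin{equation}\label{init}
|\im(\Lambda_0-\Lambda_0^*)(w)|\le CK\qquad(w\in\Hp,\ |w-nx_*|\le Cn^{1-\epsilon}).
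\end{equation}

\emph{Step 1: the noise.} Up to a real constant,
\begin{equation}\label{evol}
\Lambda_{j+1}(w)=\Lambda_j(w)-\int_0^1\log(1+U_j(w-a))\,da+Y_j(w),
\end{equation}
where $Y_j(w)=\int_0^1\log Z_j(w-a)\,da$. Interlacing gives $-\pi<\im\log(p_{j+1}/p_j)<0$, so $|\arg Z_j|<\pi$. On this branch, $|\arg Z|\le C|Z-1|$ and $|\arg Z-\im Z|\le C|Z-1|^2$. By Lemma \ref{step}, the conditional mean and second moment of $\arg Z_j(w)$ are $O(\im U_j(w)/\im w)$.

Let $\im w\ge4$. Both $\im Y_j(w)$ and $\im w\cdot Y_j'(w)$ are integrals of $\arg Z_j$ against bounded measures on the disc of radius $\im w/2$ around $w$. They are therefore bounded, and by Harnack's inequality they satisfy the same moment estimates.

\emph{Step 2: the characteristic.} Fix a target vertex $x$ on line $S$. Let $u$ be the value of the local solution at the point $x+i\eta$ on this line. Put $\mu=\log(1+1/u)$ and $\gamma=\sin|\im\mu|$. Since $\gamma\ge c\eta/n$, we can choose $\eta\le n^{2/3}$ with $\eta\gamma=K^4$. The symmetry $(x,t,h)\mapsto(t-x,t,t-h)$ maps patterns to patterns and $u$ to $-1-\bar u$. So we may assume that $|1+u|\ge1/2$. Define
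\[
w_j=x+i\eta+(S-j)u,\qquad\eta_j=\im w_j,\qquad\lambda_j=\frac{\im u}{\eta_j},\qquad e_j=m_j(w_j)-\mu.
\]
Then $\eta_{j+1}=(1-\lambda_j)\eta_j$, $\sum_{j<S}\lambda_j\le C\log n$, and $|u|\gamma/\eta_j\le2\lambda_j$. By \eqref{init} and the gradient estimate for harmonic functions, $|e_0|\le CK/\eta_0$.

Stop at the first $j$ with $|e_j|>K^2/\eta_j$. Before that time $|e_j|\le\gamma/K^2$. Since $U_j=1/(e^{m_j}-1)$, we have
\[
|U_j(w_j)-u|=|u||1+u||e_j|(1+O(K^{-2}))\le2K^{-2}\im u.
\]
The Schwarz--Pick lemma gives $|m_j'(w_j)|\le(1+K^{-2})\gamma/\eta_j$. Together with the Harnack and Cauchy estimates, it also shows that within a bounded distance of $w_j$,
\[
|m_j'|+\eta_j|m_j''|\le C\gamma/\eta_j,\qquad|U_j'|+\eta_j|U_j''|\le C\lambda_j,\qquad|1+U_j|\ge1/4.
\]
Differentiate \eqref{evol}, evaluate at $w_{j+1}=w_j-u$, and use $U_j'=-U_j(1+U_j)m_j'$. This gives
\[
e_{j+1}-e_j=(U_j(w_j)-u)\,m_j'(w_j)+O(\lambda_j/\eta_j)+Y_j'(w_{j+1}).
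\]
By \eqref{sin}, the first term on the right has modulus at most $\lambda_j|e_j|+O(\lambda_j/\eta_j)$.

Up to time $j$, the martingale part of $\sum_iY_i'(w_{i+1})$ has increments $O(1/\eta_j)$ and total conditional variance $O(\eta_j^{-2}\log n)$. By Freedman's inequality \cite{Fr} it is at most $K/\eta_j$ w.o.p. Hence, up to and including the stopping time,
\[
|e_j|\le\frac{CK}{\eta_j}+\Sigma_j,\qquad\Sigma_j=\sum_{i<j}\lambda_i|e_i|.
\]
It follows that $\eta_{j+1}\Sigma_{j+1}\le\eta_j\Sigma_j+CK\lambda_j$, and so $\eta_j|e_j|\le CK\log n<K^2$. Thus w.o.p.\ we never stop.

Next take imaginary parts in \eqref{evol}. The increment of $\im\Lambda_j(w_j)$ is
\[
-\im\big[u\,m_j(w_j)+\log(1+U_j(w_j))\big]+O(\lambda_j)+\im Y_j(w_{j+1}).
\]
As a function of $m_j(w_j)$, the bracket has derivative $u-U_j(w_j)$. So it differs from $u\mu+\log(1+u)$ by $O(|u||e_j|^2)=O(\lambda_j)$. Summing, and using \eqref{char}, \eqref{init} and Freedman's inequality again, we get w.o.p.
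\begin{equation}\label{end}
|\im(\Lambda_S-\Lambda_S^*)(x+i\eta)|\le CK,\qquad\eta\,|(\Lambda_S-\Lambda_S^*)'(x+i\eta)|\le K^2.
\end{equation}

\emph{Step 3: return to the real line.} For $F=\Lambda_S$ or $F=\Lambda_S^*$, Taylor's formula gives
\[
\big|\im F(x)-\im F(x+i\eta)+\eta\re F'(x+i\eta)\big|\le\int_0^\eta a|F''(x+ia)|\,da.
\]
By the Schwarz--Pick lemma and Harnack's inequality, the integrand is at most $C\sin|\im F'(x+ia)|\le C\min(1,\eta\gamma/a)$. So the integral is $O(K^4\log n)$. Together with \eqref{end} and a union bound over the target vertices, this proves the proposition.
\end{proof}

\section{Concentration of the Height Function}\label{s:rigid}

\subsection{A Maximum Principle}

\begin{Lem}\label{max}
Fix $\epsilon,\delta>0$. Let $q\in\LL$ and $a\in\R^2$. Let $D\ni q$ be an open subset of $\PP$, of diameter at most $n^{-\epsilon}$, with $D+a\subset\PP$. Put $\tilde h(p)=h_n(p+a)$. Then w.o.p.
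\[
\tilde h(q)-H(q)\le E+n^{\delta-1},\qquad\text{where }E=\max_{\partial D}(\tilde h-H).
\]
\end{Lem}

\begin{proof}
By compactness we may assume that $D$ lies in a small neighbourhood of one of finitely many points $q_0\in\overline\LL$. Let $\hat H$ be the height of a local solution at $q_0$ from Lemma \ref{chart}. Proposition \ref{model}, with smaller exponents, gives an independent pattern $g$ that is Gibbs around $nD$ and has $|g_n-\hat H|\le n^{\delta-1}/10$ there w.o.p. Translate $g$ by a lattice vector nearest to $na$, and apply the monotone coupling on the vertices in $n(D'+a)$, where $D'\subset D$ is a given open set. Rounding costs $O(1/n)$, so w.o.p.
\begin{equation}\label{maxloc}
\sup_{D'}(\tilde h-\hat H)\le\max_{\partial D'}(\tilde h-\hat H)+\tfrac12n^{\delta-1}.
\end{equation}
If $q_0$ is liquid or a cusp, this proves the lemma.

Otherwise, put $q_0$ at the origin and let $\mathsf l$ be the tangent there. Apply \eqref{maxloc} to the part of $D$ on the same side of $\mathsf l$ as $q$. It remains to show that $\tilde h-H\le E+\frac12n^{\delta-1}$ on $\mathsf l\cap D$.

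If $\mathsf l$ has a lattice direction, then $H$ has slope identically $0$ or identically $1$ along it. So $\tilde h-H$ is monotone on each segment of $\mathsf l\cap D$, and the bound follows.

If not, permute the coordinates so that $u_0>0$, and normalise $H(0)=0$. Then $H=0$ on $\mathsf l$. Both $H$ and $\tilde h$ are nondecreasing in $x$ and in $t$, so $H\le0$ on the side $x+u_0t<0$. There are two cases for the other side.

Suppose that it contains a local component of $\LL$. The local solution of that component has $\hat H=H$ on this side and $\hat H=0\ge H$ on the first side. So \eqref{maxloc} with $D'=D$ gives the bound.

Suppose that it contains none. By Proposition \ref{geom}(c), $H=0$ on this side outside the open quadrant $x,t>0$. From any point of $\mathsf l\cap D$ we can then move to $\partial D$ in the direction $(1,0)$ or $(0,1)$ with $H=0$ all the way. Since $\tilde h$ does not decrease along the way, the bound follows.
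\end{proof}

\subsection{Two Properties of the Limit Shape}

\begin{Lem}\label{touch}
Suppose that a $C^1$ function touches $H$ from below at $q\in\PP$, and that its gradient $\rho$ at $q$ lies inside $\TT$. Then $q\in\LL$.
\end{Lem}

\begin{proof}
Suppose not. By Proposition \ref{geom}, the essential supremum of $\sigma(\nabla H)$ on the disc $|p-q|\le r$ tends to $0$ with $r$. Put
\[
\phi(p)=H(q)+\rho\cdot(p-q)+cr(1-2|p-q|^2/r^2).
\]
For a small fixed $c$, the gradient of $\phi$ on the disc stays in a compact subset of the interior of $\TT$. For small $r$ we have $\phi<H$ on the boundary of the disc, while $\phi(q)>H(q)$. Replacing $H$ by $\max(H,\phi)$ in the disc increases the entropy, a contradiction.
\end{proof}

\begin{Lem}\label{cover}
There are $J,C,r_2$ such that the following holds for all $q\in\LL$ and all small $\alpha$. The points $q'\in\LL$ with $|q'-q|\le r_2$ and $|\rho_i(q')/\rho_i(q)-1|\le\alpha$ for $i=1,2,3$ can be covered by $J$ discs of radius $C\alpha^{1/J}$.
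\end{Lem}

\begin{proof}
By compactness we may work near a point $(x_0,t_0)\in\overline\LL$, in coordinates where $U$ is bounded. Each $\sin\pi\rho_i$ changes by a factor $1+O(\alpha)$ between $q$ and $q'$. Since $|U|=\sin\pi\rho_2/\sin\pi\rho_1$, it follows from \eqref{slope} that $|U(q')-U(q)|\le C\alpha$.

Near a point of $\EE$, on each local component, $t=\im Q(U)/\im U$ and $x=\re Q(U)-t\re U$ are Lipschitz functions of $U$. So two discs suffice.

Near a liquid point, $w=x+(t-t_0)U(x,t)$ is a local coordinate, and $U(x,t)=U(w,t_0)$ is holomorphic in $w$. It is not constant, because $U$ has real boundary values. The claim now follows from the Weierstrass preparation theorem.
\end{proof}

\subsection{Proof of Theorem \ref{rigid}}

By the point reflection it is enough to bound $h_n-H$ from above. For $a\in\R^2$ put $|a|_\TT=\max(a_1,a_2,0)$. For $\kappa>0$, let $R_\kappa(a)$ be the root $R>|a|_\TT$ of
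\[
(R-a_1)(R-a_2)R=\kappa^3.
\]
If $X=(R-a_1,R-a_2,R)$, then the gradient $\rho$ of $R_\kappa$ at $a$ has $\rho_i$ proportional to $1/X_i$. In particular it lies inside $\TT$. Let $\mathcal A(\kappa,A)$, for $A\ge0$, be the event that
\begin{equation}\label{barrier}
h_n(p)\le H(q)+R_\kappa(p-q)+A\qquad\text{whenever the segment }[q,p]\text{ lies in }\overline\PP.
\end{equation}
For a large constant $\kappa_0$, the event $\mathcal A(\kappa_0,0)$ is certain. Taking $q=p$ shows that $\mathcal A(\kappa,A)$ implies $h_n\le H+\kappa+A$.

If a segment $[q,p]\subset\overline\PP$ meets $\partial\PP$, then $h_n=H$ at the meeting point. Since both functions have gradient in $\TT$, we get
\begin{equation}\label{trivial}
h_n(p)\le H(q)+|p-q|_\TT.
\end{equation}
So only segments inside $\PP$ matter in \eqref{barrier}.

Fix small $\epsilon,\delta>0$, and put $\ell=n^{-2\epsilon}$ and $\alpha=\ell^{J+1}$.

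\begin{Lem}\label{slide}
Let $\kappa\le\kappa_0$ and $\kappa'=\kappa e^{-\alpha^2/3}$. W.o.p., if $\mathcal A(\kappa,A)$ holds, then so does $\mathcal A(\kappa',A+2n^{\delta-1})$.
\end{Lem}

\begin{proof}
Fix a face of the rescaled lattice in $\overline\PP$. Choose a point $v$ of this face and a point $q$, with $[q,v]\subset\overline\PP$, that minimise $H(q)+R_{\kappa'}(v-q)$. Put $a=v-q$. There are $O(n^2)$ faces, and $h_n$ varies by $O(1/n)$ on each. So it is enough to show that w.o.p., on $\mathcal A(\kappa,A)$,
\begin{equation}\label{goal}
h_n(v)\le H(q)+R_{\kappa'}(a)+A+n^{\delta-1}.
\end{equation}
By \eqref{trivial} we may assume that $[q,v]\subset\PP$. Then a constant minus $R_{\kappa'}(v-\cdot)$ touches $H$ from below at $q$. By Lemma \ref{touch}, $q\in\LL$, and $\rho_i(q)$ is proportional to $1/X_i$, where $X$ is the vector associated with $R_{\kappa'}(a)$. Note that $0<X_i\le C$.

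We have $\alpha^{1/J}=o(\ell)$. By Lemma \ref{cover}, one of the radii $\ell'\in\{\ell,2\ell,\dots,(J+1)\ell\}$ has the following property:
\begin{itemize}
\item[$(*)$] no $q''\in\LL$ within $C\alpha$ of the circle $|q'-q|=\ell'$ has $|\rho_i(q'')/\rho_i(q)-1|\le C\alpha$ for all $i$.
\end{itemize}
Let $D$ be the set of $q'$ with $|q'-q|<\ell'$ and $[q',q'+a]\subset\PP$. By Lemma \ref{max}, \eqref{goal} follows if we show that on $\mathcal A(\kappa,A)$,
\begin{equation}\label{bdry}
h_n(q'+a)\le H(q')+R_{\kappa'}(a)+A\qquad(q'\in\partial D).
\end{equation}

If $[q',q'+a]$ meets $\partial\PP$, this follows from \eqref{trivial}. So let $|q'-q|=\ell'$. Put $p'=q'+a$ and $\mathsf h=H(q')+R_{\kappa'}(a)$. For a point $q''$, define
\[
Y=\Gamma(p',\mathsf h)-\Gamma(q'',H(q'')),\qquad\theta_i=\log(Y_i/X_i).
\]
Let $\mathcal S$ be the compact set of $q''$ with $[q'',p']\subset\overline\PP$, all $Y_i>0$, and Euclidean norm $|\theta|\le\alpha$. It contains $q'$, where $\theta=0$, and it lies within $C\alpha$ of $q'$. There are three cases.

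First, suppose that $[q'',p']$ meets $\partial\PP$ for some $q''\in\mathcal S$. Since all $Y_i>0$, \eqref{trivial} gives $h_n(p')\le\mathsf h$, and \eqref{bdry} holds.

Second, suppose that $\sum_i\theta_i\ge\alpha^2$ for some $q''\in\mathcal S$. Then $Y_1Y_2Y_3\ge\kappa^3$, so $H(q'')+R_\kappa(p'-q'')\le\mathsf h$. Now \eqref{bdry} follows from $\mathcal A(\kappa,A)$.

Third, suppose that neither happens. The function $F=\sum_i\theta_i-|\theta|^2$ vanishes at $q'$ and is negative where $|\theta|=\alpha$. So it attains its maximum over $\mathcal S$ at an interior point $q''$. As a function of $Y$, it has
\[
\frac{\partial F}{\partial Y_i}=\frac{(1-2\theta_i)e^{-\theta_i}}{X_i}=\frac{1+O(\alpha)}{X_i}.
\]
Its level surface through the maximum therefore defines a smooth function that touches $H$ from below at $q''$, with gradient $\rho_i(q)(1+O(\alpha))$. Lemma \ref{touch} gives $q''\in\LL$, contradicting $(*)$. So the third case does not occur.
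\end{proof}

Start from $\mathcal A(\kappa_0,0)$ and apply the lemma $C\alpha^{-2}\log n$ times, until $\kappa\le1/n$. The failure probabilities add up. We get w.o.p.
\[
h_n\le H+Cn^{4(J+1)\epsilon+\delta-1}\log n.
\]
Since $J$ does not depend on $\epsilon$ or $\delta$, Theorem \ref{rigid} follows. \qed

\section{Proof of Main Result}\label{s:main}

\subsection{The Frozen Region Inside the Cusp}

We use the coordinates \eqref{zy}. For the local solution at the cusp, $v=1+U$ solves
\begin{equation}\label{cubic}
z=yv-bv^3+O(v^4).
\end{equation}
In the frozen wedge inside the cusp, $v$ is the middle root and has the sign of $z$. By \eqref{slope} and Lemma \ref{chart}, in the wedge near the cusp,
\[
H=\max(L_1,L_2),\qquad L_1=H(x_c,t_c)+x-x_c,\quad L_2=H(x_c,t_c)+t-t_c.
\]
Note that $L_1-L_2=z$. At fixed $z$, the functions $H-L_i$ and $h_n-L_i$ are nondecreasing in $y$. Hence
\begin{equation}\label{above}
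H\ge\max(L_1,L_2)
\end{equation}
on all segments in $\overline\PP$ that start in the wedge and go in the direction of increasing $y$.

Let $p_0$ be the first point of $\partial\PP$ on the ray $z=0$, $y>0$. The next lemma is in the spirit of De Silva and Savin \cite{DS}.

\begin{Lem}\label{crease}
We have $H=L_1=L_2$ on the ray up to $p_0$, and $p_0$ is a vertex of $\PP$. Consequently $x_c-t_c\in\Z$, the functions $nL_i(\cdot/n)$ are integers on the lattice, and $h_n\le H$ on the ray up to $p_0$.
\end{Lem}

\begin{proof}
Suppose that $H>L_1$ at a point $y=y_2$ of the ray before $p_0$. Take a thin rectangle $|z|\le\eta$, $y_1\le y\le y_2$ in $\PP$, whose side $y=y_1$ lies in the wedge. By \eqref{above}, for small $c>0$ the plane $\phi=\frac12(L_1+L_2)+c(y-y_1)$ satisfies $\phi\le H$ on the boundary of the rectangle. Its gradient lies in $\TT$. By Jensen's inequality, replacing $H$ by $\max(H,\phi)$ in the rectangle does not decrease the entropy. By uniqueness, $H\ge\phi$ in the rectangle. This is false on the ray just after $y_1$.

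If $p_0$ were interior to a horizontal side, then $H=L_2$ on that side. This contradicts \eqref{above} for small $z>0$. A vertical side is excluded in the same way. So $p_0$ is a vertex. The remaining claims follow since $h_n(p_0)=H(p_0)$.
\end{proof}

\subsection{Absence of Defects}

Choose $\ell=n^{-1/100}+O(1/n)$ so that $t_*=t_c-\ell$ lies in $\Z/n$. Put $x_*=x_c-\ell$, which then also lies in $\Z/n$.

\begin{Lem}\label{defects}
W.o.p., $h_n=H$ on the segment $y=\ell$, $|z|\le\ell^3/3$.
\end{Lem}

\begin{proof}
Put $\omega=n^{-1/3}$ and $\lambda(y)=\ell^2(y-\ell/2)$. For small $z$, let $y(z)$ be the first value of $y$ at which the line with this $z$, followed from the wedge, meets $\partial\PP$. Let
\[
D=\{(z,y):-\omega<z<\lambda(y)+\omega,\ y<y(z)\}.
\]
On $D$ we have $y\ge\ell/4$ and $|z|\le C\ell^2$. At $y=\ell/4$ the wedge has width of order $\ell^{3/2}$. So \eqref{above} holds on $\overline D$, that is, $L_1-H\le\min(z,0)$.

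No vertex of $\PP$ has a small nonzero $z$. So $\partial D$ consists of its left and right sides, parts of $\partial\PP$, and possibly a part of the line $z=0$ beyond $p_0$. On the last two, $h_n\ge L_1$ always. By Theorem \ref{rigid}, w.o.p.\ $h_n\ge L_1$ also at the left side, and $h_n\ge L_1-n^{1/100-1}$ at the right side.

We now build a model for comparison, in lattice units. On the line nearest to $y=0$, start independent walks at the sites nearest to $z=n\lambda(0)+jn^{3/5}$, for $1\le j\le n^{1/20}$. When $y$ increases by one, each walk increases $z$ by one with probability $\ell^2$ and otherwise stays. W.o.p., for $Cn$ steps all walks remain within $n^{3/5}/3$ of their means. They are then disjoint and stay between the rescaled lines $z=\lambda(y)$ and $z=\lambda(y)+\omega/2$.

Condition the walks to be disjoint, and let $g$ be $nL_1(\cdot/n)$ minus the number of walks to the left. This is a Gibbs height function, because the weight of a family of walks depends only on its endpoints. W.o.p.\ $g\le h$ on the outer neighbours of the vertices in $nD$. By the monotone coupling, w.o.p.\ $h_n\ge L_1$ at the vertices of $D$ with $z\le\lambda(y)$.

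The function $h_n-L_1$ is nonincreasing in $z$, and it is at most $0$ at $z=0$ by Lemma \ref{crease}. Hence w.o.p.\ $h_n=L_1$ for $0\le z\le\ell^3/3$ and $0.9\ell\le y\le2\ell$. The symmetry $x\leftrightarrow t$ gives the other half of the segment.
\end{proof}

\subsection{Comparison with an Interlacing Pattern}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemma \ref{top} to the local solution at the cusp, with the point $(x_*,t_*)$ and $k=200$. Define a top line at $t=nt_*$ as follows. For $|x/n-x_c|\le3\ell$ it has the same heights as $h$, and elsewhere it has the increments of $\lfloor n\tilde H(x/n)\rfloor$. Let $g$ be a pattern with this top line, otherwise independent of $h$.

By Theorem \ref{rigid} and Lemma \ref{defects}, w.o.p.\ the top line is \emph{good}: its heights are within $Cn^{1/100}$ of $n\tilde H(x/n)$, and equal to it for $|x/n-x_*|\le\ell^3/3$. If it is not good, replace it by a fixed good one. Proposition \ref{model}, with $\epsilon=1/200$ and $\delta=1/100$, shows that w.o.p.
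\begin{equation}\label{gH}
|g_n-H|\le n^{1/20-1}\qquad\text{for }|x-x_c|\le3\ell,\ t_*\le t\le t_c+2\ell.
\end{equation}

\emph{Step 1: the limit for $g$.} Move the origin of the lattice to $(nx_*,nt_*)$, and put $T=\lfloor n\ell\rfloor$ and $M=T(bn)^{-1/3}$. We check \eqref{crit} for any sequence of good top lines $\beta$. Consider the signed measures
\[
\sum_{k\in\beta}\delta_k-\sum_{k=0}^T\delta_k\qquad\text{and}\qquad\big(\tilde\rho(x_*+x/n)-1_{[0,n\ell]}(x)\big)\,dx.
\]
Both vanish on $|x|\le n\ell^3/4$. Their distribution functions, normalised to vanish there, differ by $O(n^{1/100})$. So at $w=M\zeta$ their Cauchy transforms differ by $O(n^{1/100}/(n\ell^3))=o(1/M)$.

Let $v_0=w/(n\ell)$, and let $v$ be the root in $\Hp$ of \eqref{cubic} with $y=\ell$ and $z=\ell v_0$. Since $v_0=O(n^{-1/3})$, we have $v/v_0=1+(1+o(1))bv_0^2/\ell$. By Lemma \ref{top}, the second Cauchy transform equals
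\[
\log\frac v{v-1}-\log\frac{v_0}{v_0-1}+o(1/M)=\frac{bv_0^2}\ell+o(1/M)=\frac{\zeta^2+o(1)}M.
\]
This is \eqref{crit}, and the other hypotheses of Theorem \ref{fixed} are clear. So the red lozenges of $g$ converge to the Cusp-Airy process in the scaling of Theorem \ref{main}, uniformly over good top lines. Also, each site in a compact scaled window carries a red lozenge with probability $O(n^{-1/3})$.

\emph{Step 2: squeezing.} Let $\Delta=\lfloor n^{1/6}\rfloor$, and define
\[
g^\pm(x,t)=g(x\pm\Delta,t\pm\Delta)\mp\Delta.
\]
Let $D^+$ be the rectangle $|x-x_c|<2\ell$, $t_*<t<t_c+\ell$. Let $D^-$ be the same rectangle with $t_*$ replaced by $t_*+\Delta/n$. Increments along $(1,1)$ are at most one, and $g=h$ on the relevant part of the top line. Hence $g^+\le h$ on the side $t=t_*$ of $D^+$, and $h\le g^-$ on the side $t=t_*+\Delta/n$ of $D^-$.

The other three sides lie in $\LL$, at distance at least $c\ell$ from $\EE$. The position is a Lipschitz function of $U$, and real values of $U$ correspond to $\EE$. So $\im U\ge c\ell$, and hence $\rho_3\ge c\ell$, near these sides. The derivative of $H$ along $(1,1)$ is $1-\rho_3$, and $\Delta\ell\gg n^{1/20}$. By \eqref{gH} and Theorem \ref{rigid}, w.o.p.\ $g^+\le h$ and $h\le g^-$ on these sides too.

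Apply the monotone coupling in $D^+$ and in $D^-$. We obtain two copies $g_1,g_2$ of $g$, on the same probability space as $h$, such that w.o.p.
\[
g_1^+\le h\le g_2^-\qquad\text{on }nD^-.
\]
Let $p$ be a vertex in a compact scaled window around the cusp. The difference $g^-(p)-g^+(p)$ is the number of red lozenges of $g$ on a diagonal segment of $2\Delta$ steps. By Step 1,
\[
\E\big[g_2^-(p)-g_1^+(p)\big]=O(\Delta n^{-1/3})\to0.
\]
The heights are integers of size $O(n)$, so $h(p)=g_1^+(p)$ with probability tending to one.

The number of red lozenges in an interval of a line $r$ is determined by the heights at its two endpoints. So for any finite family of scaled intervals, $h$ and $g_1^+$ have the same counts with probability tending to one. The shift by $\Delta=o(n^{1/3})$ does not affect the scaling limit. By Step 1, the red lozenges of $h$ converge to the Cusp-Airy process.
\end{proof}

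\end{document}
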